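\documentclass[12pt]{amsart}

\usepackage{geometry}
\usepackage{amsmath, amssymb, amsthm}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ol}{\mathcal{O}_{\lambda}}
\newcommand{\lie}[1]{\mathfrak{#1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Gromov width of coadjoint orbits in U(n)]
{A short proof of the lower bound for Gromov width of coadjoint orbits in U(n).}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short, self-contained proof of Pabiniak's theorem that the Gromov
width of the $U(n)$ coadjoint orbit through $\diag(\lambda_1,\ldots,\lambda_n)$
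is at least the smallest positive difference $a$ of two eigenvalues. The
multiplicities are arbitrary. In the chart given by the Gram--Schmidt process,
the symplectic form has a K\"ahler potential bounded below by $a\log(1+|z|^2)$.
For $b<a$, the ball of capacity $b$ is $\C^D$ with the potential
$b\log(1+|z|^2)$. Moser's flow from the second form to the first decreases the
difference of the potentials, so it cannot escape to infinity, and it embeds
the ball. A last step extends the argument to all compact connected Lie groups.
\end{abstract}

\maketitle
\tableofcontents

%-------------------------------------------------------------------
\section{Introduction}

By Gromov's nonsqueezing theorem \cite{G}, volume is not the only obstruction
to embedding a ball symplectically. The size of the balls that fit into a
symplectic manifold is therefore an interesting invariant. Write
$$B^{2D}_b=\{z\in\C^D \mid \pi|z|^2<b\},\qquad
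\omega_{std}=\sum dx_j\wedge dy_j,$$
for the ball of capacity $b$ and its symplectic form. For $(M,\omega)$ of
dimension $2D$, the supremum of those $b$ for which $B^{2D}_b$ admits a
symplectic embedding into $M$ is called the \textbf{Gromov width} of $M$.

Our manifolds are the coadjoint orbits of $U(n)$. The trace pairing turns the
orbit through $\lambda=\diag(\lambda_1,\ldots,\lambda_n)$ into the set
$\Ol=\{q\lambda q^*\mid q\in U(n)\}$ of Hermitian matrices with spectrum
$\lambda$. It carries the Kostant--Kirillov form $\omega$, normalized as in
\cite{P1} (see Section \ref{kks}). We give a new proof of the following result.

\begin{theorem}\label{main}
Let $\lambda_1\geq\ldots\geq\lambda_n$ be real numbers, not all equal. Then
$(\Ol,\omega)$ has Gromov width at least
$$a:=\min\{\lambda_i-\lambda_j\mid\lambda_i>\lambda_j\}.$$
\end{theorem}

For orbits with at most one repeated eigenvalue this is the main theorem of
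Pabiniak's paper \cite{P1}. Grassmannians had been treated by Karshon and Tolman
\cite{KT}, and generic orbits by Zoghi \cite{Z}. Pabiniak removed the condition
on multiplicities in \cite{P2}, and Caviedes Castro \cite{CC} showed that the
bound is sharp. The proofs in \cite{P1,P2} construct the Gelfand--Tsetlin torus
action, study the edges of its polytope, and then apply a classification theorem
for noncompact Hamiltonian torus manifolds. For rational $\lambda$, Fang,
Littelmann and Pabiniak \cite{FLP} gave another proof, valid for all compact
simple groups, through Newton--Okounkov bodies and toric degenerations.

The proof below uses the Gram--Schmidt process, the Cauchy--Binet formula and
one ordinary differential equation. We write $\omega$ in a chart $\C^D$ as
$dd^c\phi$, observe that $\phi\geq a\log(1+|z|^2)$, and show that this inequality
produces the balls. There is no torus action, polytope or degeneration, and no
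case distinction according to multiplicities or rationality.

Several ingredients are known. The potential $\phi$ is classical; see
Alekseevsky and Perelomov \cite{AP} and \cite[Theorem 10]{LMZ}. The idea that
logarithmic growth of a potential yields balls comes from the relation between
Seshadri constants and Gromov width, due to McDuff and Polterovich \cite{MP} (see
also \cite{BC}). The closest work to ours is that of Witt Nystr\"om
\cite[Theorems B and D]{WN}, whose condition that one potential ``grows faster''
than another is the hypothesis of our Proposition \ref{embed}. He works with an
ample line bundle and glues two potentials by a regularized maximum, after which
Moser's theorem \cite{M} applies. The recent preprint \cite{O} also glues
potentials, and then uses a compactly supported Moser flow. Our simplification of
this step is that nothing has to be glued or cut off: the Moser vector field is
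a negative gradient of the difference of the potentials, and this alone keeps its
trajectories bounded. Related uses of Moser's method on noncompact manifolds
appear in \cite{EG} and \cite{KT}.

\textbf{Organization.} Section \ref{prelim} proves the embedding criterion and
fixes conventions. Section \ref{chart} computes the potential, and Section
\ref{mainproof} deduces Theorem \ref{main}. The proof is then complete. Section
\ref{groups} adapts it to the other compact groups, and Section \ref{examples}
writes out the potential for a few small orbits.

%-------------------------------------------------------------------
\section{Preliminaries}\label{prelim}

\subsection{K\"ahler forms on $\C^D$}
Let $J$ denote multiplication by $i$. For a smooth real function $f$ put
$$d^cf=\frac{1}{2\pi}\im\partial f=-\frac{1}{4\pi}\,df\circ J,
\qquad\text{so that}\qquad dd^cf=\frac{1}{2\pi i}\,d\partial f .$$
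A closed real $(1,1)$-form $\Omega$ is \textbf{K\"ahler} if $\Omega(\xi,J\xi)>0$
for all $\xi\neq0$. Such a form is symplectic. The basic example is the
Fubini--Study form $\omega_{FS}=dd^c\log(1+|z|^2)$. It gives a standard model
of the ball (compare \cite{LZ}).

\begin{lemma}\label{ball}
For $b>0$, the ball $B^{2D}_b$ is symplectomorphic to $(\C^D,b\,\omega_{FS})$.
\end{lemma}

\begin{proof}
The map $\Theta(z)=\sqrt{b/\pi}\;z/\sqrt{1+|z|^2}$ is a diffeomorphism
$\C^D\to B^{2D}_b$. We have $\omega_{std}=d\alpha$ with
$\alpha=\frac12\im\sum\bar z_j\,dz_j$. As $\Theta$ multiplies $z$ by a real
function,
\[
\Theta^*\alpha=\frac{b}{\pi}\,\frac{\alpha}{1+|z|^2}=b\,d^c\log(1+|z|^2).
\qedhere
\]
\end{proof}

\begin{proposition}\label{embed}
Let $\omega_0$ and $\omega_1=\omega_0+dd^cf$ be K\"ahler forms on $\C^D$, where
$f$ is smooth and $f(z)\to+\infty$ as $|z|\to\infty$. Then $(\C^D,\omega_0)$
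embeds symplectically into $(\C^D,\omega_1)$.
\end{proposition}

\begin{proof}
For $t\in[0,1]$ the form $\omega_t=(1-t)\omega_0+t\omega_1$ is K\"ahler. Define a
vector field $X_t$ by $\iota(X_t)\omega_t=-d^cf$. Evaluating this equation on
$JX_t$ gives
$$df(X_t)=-4\pi\,\omega_t(X_t,JX_t)\leq0 .$$
Hence the trajectory starting at $z$ stays in the compact set $\{f\leq f(z)\}$,
and the flow $\psi_t$ of $X_t$ is defined on all of $\C^D$ for $0\leq t\leq1$.
By Cartan's formula,
$$\frac{d}{dt}\,\psi_t^*\omega_t
=\psi_t^*\bigl(dd^cf+d\,\iota(X_t)\omega_t\bigr)=0 ,$$
so $\psi_1^*\omega_1=\omega_0$. Like every flow map, $\psi_1$ is a diffeomorphism
onto an open set.
\end{proof}

\subsection{The symplectic form of a coadjoint orbit}\label{kks}
For $A\in\Ol$ and skew-Hermitian matrices $\xi,\eta$, the Kostant--Kirillov form
is
$$\omega_A([\xi,A],[\eta,A])=-\frac{1}{2\pi i}\tr(A[\xi,\eta]).$$
This is the normalization of \cite{P1}: a Hermitian matrix $X$ generates
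conjugation by $e^{2\pi itX}$, and the inclusion of $\Ol$ is the moment map.
The Maurer--Cartan form $\theta=q^*dq$ of $U(n)$ satisfies
$d\theta(\xi,\eta)=-[\xi,\eta]$ on left-invariant vector fields. Therefore the
pullback of $\omega$ under $q\mapsto q\lambda q^*$ is
\begin{equation}\label{pullback}
\frac{1}{2\pi i}\,d\tr(\lambda\,q^*dq).
\end{equation}

Commutators are traceless, so adding a scalar matrix to $\lambda$ does not change
the symplectic manifold. We may thus assume that $\lambda_n=0$. Put
$$a_k=\lambda_k-\lambda_{k+1},\qquad S=\{k<n\mid a_k>0\}.$$
Then $a=\min_{k\in S}a_k$ and $\lambda_j=\sum_{k\in S,\,k\geq j}a_k$.

We divide $n\times n$ matrices into blocks according to the multiplicities of
$\lambda$. The stabilizer of $\lambda$ consists of the block diagonal unitary
matrices. So $\dim\Ol=2D$, where $D$ is the number of positions below the
diagonal blocks, that is, of pairs $(l,j)$ with $\lambda_l<\lambda_j$.

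%-------------------------------------------------------------------
\section{A K\"ahler potential for the orbit}\label{chart}

\subsection{The Gram--Schmidt chart}
Index the coordinates $z_{lj}$ of $\C^D$ by the pairs with $\lambda_l<\lambda_j$.
Let $u=u(z)$ be the matrix with the entries $z_{lj}$ in these positions, with
$1$ on the diagonal, and with $0$ elsewhere. These matrices form a group $N$,
the block lower triangular matrices whose diagonal blocks are identities. The
Gram--Schmidt process writes
$$u=qr,$$
with $q$ unitary and $r$ upper triangular with positive diagonal, both smooth in
$z$. Define
$$F\colon\C^D\to\Ol,\qquad F(z)=q\lambda q^*.$$

\begin{lemma}\label{injective}
The map $F$ is injective.
\end{lemma}

\begin{proof}
If $u=qr$ and $u'=q'r'$ give the same point, then $q^{-1}q'$ is block diagonal.
So $u^{-1}u'=r^{-1}(q^{-1}q')r'$ is block upper triangular. It also lies in $N$,
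hence it is the identity.
\end{proof}

\subsection{The potential}
Let $u_k$ and $q_k$ consist of the first $k$ columns of $u$ and $q$, and put
$$\Delta_k=\det(u_k^*u_k),\qquad \phi=\sum_{k\in S}a_k\log\Delta_k .$$

\begin{lemma}\label{potential}
We have $F^*\omega=dd^c\phi$.
\end{lemma}

\begin{proof}
Let $r_k$ be the top left $k\times k$ submatrix of $r$. Then $u_k=q_kr_k$, and
$q_k^*q_k$ is the identity. Since $u_k$ is holomorphic in $z$,
\begin{align*}
\partial\log\Delta_k&=\tr\bigl((u_k^*u_k)^{-1}u_k^*\,du_k\bigr)
=\tr\bigl(r_k^{-1}q_k^*\,(dq_k\,r_k+q_k\,dr_k)\bigr)\\
&=\tr(q_k^*dq_k)+d\log\det r_k .
\end{align*}
Here $\tr(q_k^*dq_k)$ is the sum of the first $k$ diagonal entries of $q^*dq$.
Multiplying by $a_k$ and summing, we find that $\partial\phi$ differs from
$\tr(\lambda\,q^*dq)$ by an exact form. Now apply $\frac{1}{2\pi i}d$ and compare
with \eqref{pullback}.
\end{proof}

\begin{lemma}\label{minors}
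For $k\in S$ we have $\Delta_k=1+|w_k|^2$, where $w_k$ is a vector of polynomials
in $z$. Every coordinate $z_{lj}$ is, up to sign, a component of some $w_k$.
\end{lemma}

\begin{proof}
By the Cauchy--Binet formula, $\Delta_k$ is the sum of the squared absolute
values of the $k\times k$ minors of $u_k$. The minor in rows $1,\ldots,k$ equals
$1$. Let $w_k$ list the others.

Given $z_{lj}$, let $k$ be the last index with $\lambda_k=\lambda_j$. Then
$k\in S$ and $j\leq k<l$. Take the minor of $u_k$ in rows $1,\ldots,k$, with row
$j$ replaced by row $l$. Apart from $z_{lj}$, its $j$-th column contains only
zeros. Deleting that column and row $l$ leaves a triangular matrix with $1$ on
the diagonal. So this minor is $\pm z_{lj}$.
\end{proof}

%-------------------------------------------------------------------
\section{Proof of the main theorem}\label{mainproof}

\begin{proof}[Proof of Theorem \ref{main}]
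By Lemmas \ref{potential} and \ref{minors},
$$F^*\omega=dd^c\phi=\sum_{k\in S}a_k\,w_k^*\omega_{FS}.$$
The maps $w_k$ are holomorphic and their components include all the coordinates,
up to sign. So every summand is nonnegative on $(\xi,J\xi)$, and for $\xi\neq0$
at least one is positive. Thus $F^*\omega$ is K\"ahler. In particular $F$ is a
local diffeomorphism, and by Lemma \ref{injective} it is a symplectic embedding
of $(\C^D,dd^c\phi)$ into $\Ol$.

Lemma \ref{minors} also gives
\begin{equation}\label{growth}
\phi\;\geq\;a\log\prod_{k\in S}(1+|w_k|^2)
\;\geq\;a\log\Bigl(1+\sum_{k\in S}|w_k|^2\Bigr)\;\geq\;a\log(1+|z|^2).
\end{equation}
Let $0<b<a$. By \eqref{growth}, the function $f=\phi-b\log(1+|z|^2)$ tends to
$+\infty$ as $|z|\to\infty$. Lemma \ref{ball}, Proposition \ref{embed} and the
map $F$ now give symplectic embeddings
\[
B^{2D}_b\;\cong\;(\C^D,b\,\omega_{FS})\;\hookrightarrow\;(\C^D,dd^c\phi)
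\;\hookrightarrow\;(\Ol,\omega).\qedhere
\]
\end{proof}

\begin{remark}\label{attained}
The open ball $B^{2D}_a$ itself embeds. Put $s=|z|^2$ and $L=\log(1+s)$, and
replace the potential $bL$ by $h(s)=a\,(L-\log(2+L))$. The function
$$sh'(s)=a\,\frac{s}{1+s}\,\frac{1+L}{2+L}$$
increases from $0$ to $a$ with positive derivative. The complex Hessian of
$h(|z|^2)$ has the positive eigenvalues $h'$ and $(sh')'$, so $dd^ch(|z|^2)$ is
K\"ahler. By the computation in Lemma \ref{ball}, the diffeomorphism
$z\mapsto\sqrt{h'(|z|^2)/\pi}\;z$ from $\C^D$ to $B^{2D}_a$ pulls $\omega_{std}$
back to this form. Finally $\phi-h\geq a\log(2+L)\to+\infty$, so Proposition
\ref{embed} applies.
\end{remark}

%-------------------------------------------------------------------
\section{Other compact Lie groups}\label{groups}

The same argument proves the lower bound for every compact connected group $K$.
For rational orbits this is the theorem of \cite{FLP}. Irrational orbits are
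studied in \cite{AHLL}, which concerns regular orbits, and in \cite{HL}, where
the general case is reduced to an algebraic conjecture. We do not know an
earlier proof that covers all orbits.

Passing to the universal cover of the derived group, we may assume that $K$ is
simply connected. Let $G$ be its complexification. Choose a maximal torus $T$
and positive roots, and extend weights to $\lie{g}$ by zero on the root spaces.
An orbit other than a point is $\Ol=K/K_\lambda$ for some
$\lambda=\sum_{k\in S}a_k\varpi_k$, where the $\varpi_k$ are distinct fundamental
weights and $a_k>0$. As in \eqref{pullback}, its symplectic form pulls back to
$\frac{1}{2\pi i}\,d\lambda(q^{-1}dq)$ on $K$. Positive coroots are sums of
simple ones, so the smallest positive pairing of $\lambda$ with a coroot is
$a=\min_{k\in S}a_k$.

\begin{theorem}\label{general}
The open ball of capacity
$a=\min\{\langle\lambda,\beta^\vee\rangle\mid
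\beta\text{ a root},\ \langle\lambda,\beta^\vee\rangle>0\}$
embeds symplectically into $\Ol$.
\end{theorem}

\begin{proof}
Section \ref{mainproof}, including Remark \ref{attained}, uses only the three
lemmas of Section \ref{chart}. We prove their analogues, using standard structure
theory (see \cite{Kn}).

Let $R$ be the set of roots $\beta$ with $\langle\lambda,\beta^\vee\rangle>0$,
and let $D=|R|=\frac12\dim\Ol$. Choose nonzero $Y_\beta\in\lie{g}_{-\beta}$. The
map $x\mapsto u=\exp\sum_{\beta\in R}x_\beta Y_\beta$ is a bijection from $\C^D$
onto a subgroup $N$ of $G$. This subgroup meets trivially the parabolic subgroup
$P$ generated by $K_\lambda$ and the positive Borel subgroup. Write $u=qr$ for
the Iwasawa decomposition, with $q\in K$ and $r\in\exp(i\lie{t})N_+\subset P$,
where $N_+$ is the unipotent radical of that Borel subgroup. Put
$F(x)=qK_\lambda$. If $F(x)=F(x')$ then $u^{-1}u'\in N\cap P$, so $F$ is
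injective.

Give the representation of highest weight $\varpi_k$ a $K$-invariant Hermitian
product, linear in the second variable. Its weight spaces are orthogonal. Let
$v_k$ be a unit highest weight vector and put $\Delta_k=|uv_k|^2$. We have
$uv_k=\rho_k\,qv_k$ with $\rho_k>0$, so
$$\partial\log\Delta_k=\frac{\langle uv_k,d(uv_k)\rangle}{\rho_k^2}
=\langle v_k,q^{-1}dq\,v_k\rangle+d\log\rho_k
=\varpi_k(q^{-1}dq)+d\log\rho_k .$$
Hence $F^*\omega=dd^c\sum_{k\in S}a_k\log\Delta_k$.

Finally $uv_k=v_k+w_k$, where $w_k$ is polynomial in $x$ and lies in the lower
weight spaces. So $\Delta_k=1+|w_k|^2$. For each $\beta\in R$ choose $k\in S$
with $\langle\varpi_k,\beta^\vee\rangle>0$. Then $Y_\beta v_k\neq0$. Let
$z_\beta$ be the component of $w_k$ along the unit vector
$Y_\beta v_k/|Y_\beta v_k|$. Expanding the exponential and comparing weights, we
get
$$z_\beta=|Y_\beta v_k|\,x_\beta+
(\text{a polynomial in the $x_\gamma$ with $\gamma$ of smaller height than }
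\beta).$$
Thus $x\mapsto z$ is a polynomial automorphism of $\C^D$, and we take $z$ as
coordinates. For fixed $k$ the chosen unit vectors have distinct weights, so they
are part of an orthonormal basis of $v_k^\perp$. In these bases every $z_\beta$
is a component of some $w_k$.
\end{proof}

For simple $K$, the upper bound of \cite{CC} shows that $a$ is exactly the
Gromov width.

%-------------------------------------------------------------------
\section{Low-dimensional examples}\label{examples}

The table lists the potential $\phi$ for three small $U(n)$ orbits. Here
$\mu_1>\mu_2>\mu_3$, and $Z$ is the lower left $2\times2$ block of $u$, with
$|Z|^2=\tr(Z^*Z)$.

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|c|l}
$n$ & $\lambda$ & $\phi$\\ \hline\hline
2 & $(\mu_1,\mu_2)$ & $(\mu_1-\mu_2)\log(1+|z_{21}|^2)$\\ \hline
3 & $(\mu_1,\mu_2,\mu_3)$ & $(\mu_1-\mu_2)\log(1+|z_{21}|^2+|z_{31}|^2)$\\
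 & & $\quad+\,(\mu_2-\mu_3)\log(1+|z_{32}|^2+|z_{21}z_{32}-z_{31}|^2)$\\ \hline
4 & $(\mu_1,\mu_1,\mu_2,\mu_2)$ & $(\mu_1-\mu_2)\log(1+|Z|^2+|\det Z|^2)$\\ \hline
\end{tabular}
\end{center}

The first orbit is a sphere of area $\mu_1-\mu_2$, which confirms the
normalization. In the other two rows, \eqref{growth} follows by discarding the
last square.

The orbit through $(\mu_1,\mu_1,\mu_2,\mu_2,\mu_3,\mu_3)$ was left open in
\cite{P1} and is covered by \cite{P2}. For it, in $2\times2$ blocks,
$$u=\begin{pmatrix}I&0&0\\X&I&0\\Y&Z&I\end{pmatrix},\qquad
\Delta_2\geq1+|X|^2+|Y|^2,\qquad \Delta_4\geq1+|Z|^2,$$
and the bound $\min\{\mu_1-\mu_2,\,\mu_2-\mu_3\}$ follows in the same way.

%-------------------------------------------------------------------
\end{document}
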